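\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{hyperref}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cd}{\operatorname{cd}}
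\newcommand{\map}{\operatorname{map}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\sep}{{\rm sep}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Composita of bounded degree]{Composita of bounded degree and a uniform kernel theorem for fields of finite cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12F10, 12G05; Secondary 19D50, 20E18}

\begin{abstract}
The Kernel Unipotent Conjecture predicts that certain large nilpotent extensions of a field are generated by small ones. We determine all Galois extensions, nilpotent or not, which lie in a compositum of extensions of bounded degree, over any field of finite virtual cohomological dimension. They are exactly those whose Galois group satisfies the laws of some finite group. This applies to every finitely generated field, and the bound depends only on the finite group and the dimension. For the maximal pro-$p$ Galois groups of such fields containing a primitive $p$-th root of unity, we show that the kernel filtration, the Zassenhaus filtration and the descending $p$-central series are uniformly cofinal. The proofs use homological stability and the Quillen--Lichtenbaum theorem. We also give examples showing that the results fail for general pro-$p$-groups of dimension two with quadratic cohomology.
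\end{abstract}
\maketitle

\section{Introduction}
In 1982, A. Merkurjev and A. Suslin \cite{MeSu} described the second Galois cohomology of a field by generators and relations. Their theorem has a consequence which can be stated without cohomology. Let $F$ be a field of characteristic not $2$, and let $L/F$ be a Galois extension whose group is a central extension of one elementary abelian $2$-group by another. Then $L$, however large, lies in a compositum of Galois extensions of degree at most $8$. This was proved by F. Villegas and by J. Min\'a\v{c} and M. Spira (see \cite{MS}), and I. Efrat and Min\'a\v{c} found the analogues for odd primes \cite{EM1,EM2}. It is a property of the absolute Galois group $G_F$ and not of $\Gal(L/F)$: in general the small extensions cannot be found inside $L$.

How far does this phenomenon go? For a pro-$p$-group $G$, let $(G^{(n)})$ be its descending $p$-central series and $(G_{(n)})$ its Zassenhaus filtration. Let $\U_n(\F_p)$ be the group of upper-triangular unipotent $n\times n$ matrices over $\F_p$. The \emph{kernel filtration} is
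\[
G_{\langle n\rangle}=\bigcap_\rho\ker(\rho\colon G\to\U_n(\F_p)),
\]
where $\rho$ ranges over all continuous homomorphisms. One has $G^{(n)}\subseteq G_{(n)}\subseteq G_{\langle n\rangle}$. Write $F(p)$ for the maximal $p$-extension of $F$ and $G_F(p)$ for its Galois group. Min\'a\v{c} and N. D. T\^an proposed the following in \cite{MT1,MT2}.

\begin{conj}[Kernel Unipotent Conjecture]\label{conj}
If $F$ contains a primitive $p$-th root of unity and $G=G_F(p)$, then $G_{(n)}=G_{\langle n\rangle}$ for all $n$.
\end{conj}

The results above give the case $n=3$. The equality for all $n$ was proved for free pro-$p$-groups by Efrat \cite{Ef}, and for odd rigid fields and Demushkin groups of rank $2$ in \cite{MT2}. A description of $G_{(n)}$ by representations of unrestricted dimension, for groups with deep relations, is given in \cite{MTTr}. Two neighbouring problems were settled recently. The Massey Vanishing Conjecture is false for odd $p$ \cite{MTTh}, and the Elementary Type Conjecture, which describes the finitely generated groups $G_F(p)$, is true \cite{Ps}. The latter does not cover number fields or function fields, whose groups are not finitely generated.

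There is no need to restrict the question to $p$-groups. Let $F^{\le N}$ be the compositum of all subextensions of $F_\sep/F$ of degree at most $N$. We ask which Galois extensions of $F$ lie in some $F^{\le N}$. Their groups must have finite exponent, but S. Checcoli and U. Zannier \cite{CZ,Ch} showed that this is not sufficient over $\Q$. (See also \cite{GG} on the subfields of these composita.) We shall answer the question for all fields of finite dimension.

\begin{defn}
A field $F$ has \emph{dimension at most $d$} if $\cd G_{F(\sqrt{-1})}\le d$. A finite group $\Gamma$ has \emph{type $(\ell,c)$} if it has normal subgroups $1=\Gamma_0\subseteq\dots\subseteq\Gamma_\ell=\Gamma$ such that each $\Gamma_{j+1}/\Gamma_j$ is a (possibly empty) product of minimal normal subgroups of $\Gamma/\Gamma_j$ of order at most $c$. A profinite group has type $(\ell,c)$ if all its finite continuous quotients do.
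\end{defn}

Every field which is finitely generated over a prime field, a local field, or an algebraically closed or real closed field has finite dimension \cite[Chapter II, \S4]{Se}. Groups of type $(\ell,c)$ need not be solvable, and their number of generators is not bounded. Our main result is the following.

\begin{thm}\label{thm:main}
For all $d,\ell,c$ there is an integer $N$ with the following property. If $F$ is a field of dimension at most $d$, then every Galois extension of $F$ whose group has type $(\ell,c)$ is contained in $F^{\le N}$.
\end{thm}

The hypothesis on the group is also necessary. So whether an extension lies in a compositum of bounded degree depends only on its Galois group.

\begin{cor}\label{cor:main}
Let $F$ be a field of finite dimension and let $L/F$ be a Galois extension. The following are equivalent.
\begin{enumerate}
\item[(a)] $L\subseteq F^{\le N}$ for some $N$.
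\item[(b)] $\Gal(L/F)$ satisfies all the laws of some finite group.
\item[(c)] $\Gal(L/F)$ has type $(\ell,c)$ for some $\ell$ and $c$.
\end{enumerate}
\end{cor}

For $p$-extensions the small extensions can be chosen inside $F(p)$. This gives Conjecture~\ref{conj} up to a uniform change of index.

\begin{thm}\label{thm:kernel}
For all $p,d,n$ there is an integer $m$ with the following property. If $F$ has dimension at most $d$ and contains a primitive $p$-th root of unity, and $G=G_F(p)$, then
\[
G_{\langle m\rangle}\subseteq G^{(n)}\subseteq G_{(n)}\subseteq G_{\langle n\rangle}.
\]
\end{thm}

The case $n=3$, with $m=p+1$, is proved in \cite[Section 6]{MT2}. We do not prove the equality in Conjecture~\ref{conj}. Our bounds $N$ and $m$ are not explicit, and we do not know whether they can be made independent of $d$.

The essential case of both theorems is a central extension of order $p$ of a compositum of many small fields $E_i$. We show that its character is the leading term of a class of odd degree in $K$-theory. This class is glued from the $K$-theories of algebras which involve only boundedly many $E_i$ at a time. By homological stability, $K$-theory in a bounded range of degrees is built from finitely many schemes of finite type. Hence all such classes are killed by extensions of bounded degree. This last argument is modelled on Suslin's method of universal homotopies \cite{Su} and on the construction of the Breen--Deligne resolution in \cite[Appendix to Lecture IV]{Sch}.

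The paper is organized as follows. In Section~\ref{sec:groups} we study the cohomology of subgroups of products of small groups. In Section~\ref{sec:central} we apply this to their central extensions. Section~\ref{sec:review} recalls the facts from $K$-theory that we need. In Section~\ref{sec:vanishing} we prove a uniform vanishing theorem, which needs no assumption on the dimension. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:kernel} in Section~\ref{sec:filtrations}. The Appendix contains examples.

\section{Some results on subgroups of products}\label{sec:groups}
Let $I$ be a finite set, let $H_i$, $i\in I$, be finite groups, and let $\Gamma$ be a subgroup of $X=\prod_{i\in I}H_i$. We call $\Gamma$ \emph{subdirect} if it maps onto each $H_i$. None of the bounds below depends on $I$.

\begin{lem}\label{lem:layer}
Assume that $\Gamma$ is subdirect. Let $Q_i$ be a minimal normal subgroup of $H_i$ (with $Q_i=1$ if $H_i=1$), and let $\Delta=\Gamma\cap\prod_iQ_i$. Then for some $I'\subseteq I$ the projection $\Delta\to\prod_{i\in I'}Q_i$ is an isomorphism.
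\end{lem}
\begin{proof}
Choose $I'$ minimal such that this projection is injective, and let $i\in I'$. The elements of $\Delta$ whose coordinates in $I'\setminus\{i\}$ are trivial form a non-trivial normal subgroup of $\Gamma$. Its image in $Q_i$ is non-trivial and normal in $H_i$, so it is $Q_i$.
\end{proof}

\begin{cor}\label{cor:type}
If $|H_i|\le c$ for all $i$, then every quotient of $\Gamma$ has type $(c,c)$.
\end{cor}
\begin{proof}
We may assume that $\Gamma$ is subdirect. By Lemma~\ref{lem:layer}, $\Delta$ is a product of minimal normal subgroups of $\Gamma$ of order at most $c$. Since $\Gamma/\Delta\subseteq\prod_iH_i/Q_i$, induction on $c$ shows that $\Gamma$ has type $(c,c)$. The type passes to quotients, because the image of a minimal normal subgroup is trivial or minimal normal.
\end{proof}

For $J\subseteq I$ put $X_J=\prod_{i\in J}H_i$. For an abelian group $V$, let $P_t(X,V)$ be the group of those functions $X\to V$ which are sums of functions depending on at most $t$ coordinates. The group $X$ acts on it by left translation. Splitting off the constant functions on each $H_i$, we see that $P_t(X,\Z)$ is free and $P_t(X,V)=P_t(X,\Z)\otimes V$.

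Fix a prime $p$ and write $P_t(X)=P_t(X,\F_p)$. Thus $P_0(X)=\F_p$ and $P_t(X)P_{t'}(X)\subseteq P_{t+t'}(X)$. We write $C(Y)$ for the space of all functions from a finite set $Y$ to $\F_p$.

\begin{lem}\label{lem:product}
The map $H^j(X,P_t(X))\to H^j(X,P_{t+1}(X))$ is zero for all $j\ge1$ and $t\geq 0$.
\end{lem}
\begin{proof}
Let $u$ be an indeterminate. The module $R=\bigoplus_tP_t(X)u^t$ is the tensor product over $\F_p[u]$ of the free $\F_p[u]$-modules $R_i=\F_p\oplus uC(H_i)[u]$. So the cochain complex of $X$ with coefficients in $R$ is quasi-isomorphic to the derived tensor product of the cochain complexes of the $H_i$ with coefficients in $R_i$.

Since $\F_p[u]$ is a principal ideal domain, each factor is quasi-isomorphic to the sum of its cohomology modules. Now $H^0(H_i,R_i)=\F_p[u]$, and $u$ kills $H^j(H_i,R_i)$ for $j\ge1$ because $C(H_i)$ is coinduced. Hence $u$ kills $H^j(X,R)$ for $j\ge1$.
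\end{proof}

We say that an $\F_p[\Gamma]$-module is \emph{$s$-bounded} if it has a filtration of length at most $s$ whose quotients are direct sums of simple modules of dimension at most $s$. This property passes to subquotients and, by Clifford's theorem, to restrictions to normal subgroups. A sum of submodules of dimension at most $s$ is $s$-bounded, as one sees from its socle series. It follows that a tensor product of two $s$-bounded modules is $s^4$-bounded, and that $P_t(X)$ is $N^t$-bounded if $|H_i|\le N$ for all $i$.

\begin{prop}\label{prop:efface}
Given $p,N,s,m$, there is an integer $t$ with the following property. If $|H_i|\le N$ for all $i$ and $M$ is an $s$-bounded $\F_p[\Gamma]$-module, then the map
\[
H^j(\Gamma,M)\to H^j(\Gamma,M\otimes P_t(X))
\]
induced by the inclusion of the constants is zero for $1\le j\le m$.
\end{prop}
\begin{proof}
We use induction on $N$, the case $N=1$ being trivial. Let $H_i'$ be the image of $\Gamma$ in $H_i$. Choosing $H_i'$-equivariant maps $H_i\to H_i'$, we get a $\Gamma$-map $P_t(\prod_iH_i')\to P_t(X)$ which preserves the constants. So we may assume that $\Gamma$ is subdirect. Let $\Delta\simeq\prod_{i\in I'}Q_i$ be as in Lemma~\ref{lem:layer}.

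\medskip
\noindent{\bf Step 1:} \emph{There is $t$, depending only on $p$ and $s$, such that $H^j(\Delta,M)\to H^j(\Delta,M\otimes P_t(X))$ is zero for all $j\ge1$.}

Each $Q_i$ is elementary abelian or a product of non-abelian simple groups. Let $A\subseteq\Delta$ be the product of those factors $Q_i$, $i\in I'$, which are $p$-groups or non-abelian. It is normal in $\Gamma$ and has index prime to $p$ in $\Delta$. So it suffices to prove the claim with $A$ in place of $\Delta$. Choosing $Q_i$-equivariant maps $H_i\to Q_i$ gives an $A$-map $P_t(A)\to P_t(X)$, so we may also replace $X$ by $A$.

Let $W$ be a simple $\F_p[A]$-module of dimension at most $s$. The factors of $A$ which are $p$-groups act trivially on $W$. If $r$ of the other factors act non-trivially, then the image of $A$ in $\GL(W)$ has order at least $2^r$, whence $r\le ps^2$. Let $\mathfrak a_i$ be the augmentation ideal of $\F_p[Q_i]$, and put $e=s(ps^2+1)$. It follows that $\prod_{i\in J}\mathfrak a_i$ kills $M$ whenever $|J|\ge e$. Since
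\[
\F_p[A]=\bigoplus_J\bigotimes_{i\in J}\mathfrak a_i,
\]
all matrix coefficients of $M$ lie in $P_e(A)$.

Let $M^0$ be $M$ with the trivial action. The formula $(\theta f)(a)=a^{-1}f(a)$ defines an $A$-isomorphism $\theta\colon M\otimes C(A)\to M^0\otimes C(A)$. Both $\theta$ and $\theta^{-1}$ raise the filtration by the $P_t(A)$ by at most $e$. So the inclusion of $M$ in $M\otimes P_{2e+1}(A)$ factors as
\[
M\xrightarrow{\ \theta\ }M^0\otimes P_e(A)\longrightarrow M^0\otimes P_{e+1}(A)\xrightarrow{\theta^{-1}}M\otimes P_{2e+1}(A).
\]
The claim follows from Lemma~\ref{lem:product}, applied to $A$.

\medskip
\noindent{\bf Step 2:} Put $M_0=M$. For $0\le a<m$ put $M_{a+1}=M_a\otimes P_{t_a}(X)$, where $t_a$ is given by Step 1 for $M_a$. The numbers $t_a$ depend only on $p,N,s,a$, and $M_m$ is $s'$-bounded for some $s'=s'(p,N,s,m)$.

Each map $M_a\to M_{a+1}$ is zero on $H^{j}(\Delta,-)$ for $j\ge 1$. So it moves a class in $H^j(\Gamma,M_a)$ one step further in the Hochschild--Serre filtration, unless the class is already in the last step. Hence for $j\le m$ the image of $H^j(\Gamma,M)$ in $H^j(\Gamma,M_m)$ consists of classes inflated from $H^j(\Gamma/\Delta,M_m^\Delta)$.

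Now $\Gamma/\Delta\subseteq\bar X=\prod_iH_i/Q_i$, and $M_m^\Delta$ is $s'$-bounded. By induction these classes die in $M_m^\Delta\otimes P_{t'}(\bar X)\subseteq M_m\otimes P_{t'}(X)$, for some $t'=t'(p,N,s,m)$. Multiplying functions, we see that $t=t_0+\dots+t_{m-1}+t'$ has the required property.
\end{proof}

\begin{cor}\label{cor:efface}
Given $N,s$, an integer $j\ge1$ and a finite abelian $p$-group $V$, there is $s'\ge s$ such that $H^j(\Gamma,P_s(X,V))\to H^j(\Gamma,P_{s'}(X,V))$ is zero whenever $|H_i|\le N$ for all $i$.
\end{cor}
\begin{proof}
For $V=\F_p$ apply Proposition~\ref{prop:efface} to $M=P_s(X)$ and multiply functions. The general case follows by induction on $|V|$, since $P_s(X,-)$ is exact.
\end{proof}

\section{Central extensions}\label{sec:central}
From now on we work in the $\infty$-category of spectra. We write $\Sph$ for the sphere spectrum, $\otimes$ for the smash product, and $Y/q$ for the cofibre of multiplication by $q$ on $Y$. A spectrum is \emph{$k$-connective} if $\pi_i=0$ for $i<k$, and \emph{$k$-truncated} if $\pi_i=0$ for $i>k$.

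We keep the notation of Section~\ref{sec:groups}. Let $\Sph^{X_J}$ be the spectrum of functions from the finite set $X_J$ to $\Sph$, and put
\[
\sS_s=\colim_{J\subseteq I,\ |J|\le s}\Sph^{X_J}.
\]
This is a spectrum with an action of $\Gamma$. Evaluation at $1\in X$ gives a non-equivariant map $\mathrm{ev}\colon\sS_s\to\Sph$.

\begin{lem}\label{lem:sphere}
The underlying spectrum of $\sS_s$ is a finite sum of copies of $\Sph$, and $\pi_j(\sS_s\otimes Y)=P_s(X,\pi_jY)$ for every spectrum $Y$.
\end{lem}
\begin{proof}
Write $\Sph^{H_i}=\Sph\oplus W_i$, where the first summand is the constants. Then $\Sph^{X_J}=\bigoplus_{J'\subseteq J}\bigotimes_{i\in J'}W_i$, functorially in $J$. Hence $\sS_s=\bigoplus_{|J'|\le s}\bigotimes_{i\in J'}W_i$. So the equivariant map $\sS_s\otimes Y\to \Sph^X\otimes Y$ is injective on homotopy groups, with the stated image.
\end{proof}

\begin{prop}\label{prop:lift}
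Let $N\ge1$, and let $Y$ be a spectrum such that $\bigoplus_j\pi_jY$ is a finite $p$-group. There is an integer $s$ with the following property. Assume that $|H_i|\le N$ for all $i$, and let
\[
1\to Z\to\tilde\Gamma\to\Gamma\to1
\]
be a central extension with $|Z|=p$. Let $\tilde\Gamma$ act trivially on $Y$. Then restriction to $Z$, followed by $\mathrm{ev}$, is a surjection
\[
\pi_1(\sS_s\otimes Y)^{h\tilde\Gamma}\to\pi_1Y^{hZ}.
\]
\end{prop}
\begin{proof}
The group $\Gamma$ acts on $W=\tau_{\ge1}(Y^{hZ})$. The sum of the homotopy groups of $W$ is a finite $p$-group which depends only on $Y$. Since $Z$ is central, $\Gamma$ acts trivially on it. As $Z$ acts trivially on $\sS_s$, we have a map $(\sS_s\otimes W)^{h\Gamma}\to(\sS_s\otimes Y)^{h\tilde\Gamma}$.

An element $u\in\pi_1W$ defines a class in $\pi_1(\sS_0\otimes\tau_{\le1}W)^{h\Gamma}$. Let $j\geq 2$, and suppose that we have lifted its image to $\pi_1(\sS_s\otimes\tau_{\le j-1}W)^{h\Gamma}$. By Lemma~\ref{lem:sphere}, the obstruction to lifting it to $\tau_{\le j}W$ lies in $H^j(\Gamma,P_s(X,\pi_jW))$. By Corollary~\ref{cor:efface} it vanishes once $s$ is increased by an amount depending only on $N,s,j$ and $Y$. After finitely many steps we obtain a class in $\pi_1(\sS_s\otimes W)^{h\Gamma}$ whose underlying element of $P_s(X,\pi_1W)$ is the constant function $u$.
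\end{proof}

\section{Review of algebraic $K$-theory}\label{sec:review}
Let $q=p^k$ with $k\ge4$, so that $K$-theory with $\Z/q$-coefficients has its usual products. Let $\Lambda=\Z[1/p,\zeta_q]$, and let $\beta\in K_2(\Lambda;\Z/q)$ be the Bott element.

We write $K(R)$ for the connective $K$-theory spectrum of a commutative ring $R$, so that $K_j(R;\Z/q)=\pi_j(K(R)/q)$. The functor $K$ commutes with finite products and filtered colimits. We put $K^+=\tau_{\ge1}K$; then $\Omega^\infty K^+(R)=B\!\GL(R)^+$. See \cite[Chapter IV]{We} for these facts.

A commutative ring is \emph{absolutely flat} if it is reduced and all its primes are maximal. Its spectrum is then profinite, and its local rings are fields. Finite \'etale algebras over such rings, and filtered colimits of such rings, are absolutely flat. Every countable ring has a universal map to an absolutely flat ring, which is again countable. It is obtained by adjoining weak inverses. Absolutely flat rings have stable rank one, so the following is a case of van der Kallen's stability theorem.

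\begin{thm}[\cite{vdK}]\label{thm:stability}
For every $j$ there is $r$ such that $H_i(\GL_r(R),\Z)\to H_i(\GL(R),\Z)$ is bijective for all $i\le j$ and all absolutely flat rings $R$.
\end{thm}

The first case of the next theorem is due to Suslin \cite{Su}. The second follows from the norm residue theorem \cite{Vo} and the motivic spectral sequence. See \cite[Chapter VI, \S\S1 and 4]{We}.

\begin{thm}\label{thm:even}
Let $E$ be a field over $\Lambda$ which is separably closed, or in which every element is a $p$-th power. Then $K_*(E;\Z/q)=(\Z/q)[\beta]$.
\end{thm}

\'Etale sheaves of spectra on a field $F$ will be taken Postnikov complete. Such a sheaf $\sF$ has a descent spectral sequence
\[
H^i(F,\pi_j\sF)\Longrightarrow\pi_{j-i}\RG(F,\sF).
\]
Thus a class in $\pi_j\RG(F,\sF)$ which vanishes over $F_\sep$ has a \emph{leading term} in $H^1(F,\pi_{j+1}\sF)$. It is natural in $F$ and $\sF$, and the leading term of $0$ is $0$. If $\cd_pF\le d$ and $\sF$ is $k$-connective with $p$-primary torsion homotopy sheaves, then $\RG(F,\sF)$ is $(k-d)$-connective. A spectrum $Y$ with an action of a finite quotient $\Gamma$ of $G_F$ defines a sheaf, and there is an inflation map $Y^{h\Gamma}\to\RG(F,Y)$.

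Let $\sK$ be the sheaf associated with $K/q$. The Quillen--Lichtenbaum theorem is another consequence of \cite{Vo}. We need only the following form of it.

\begin{thm}[see \cite{RO,CM}]\label{thm:QL}
If $E$ is a field over $\Lambda$ with $\cd_pE\le d$, then $K_j(E;\Z/q)\to\pi_j\RG(E,\sK)$ is bijective for $j>d$.
\end{thm}

\section{A uniform vanishing theorem}\label{sec:vanishing}
If $F$ contains a primitive $p$-th root of unity, we let $F_p^{\le N}$ be the compositum of all subextensions of $F(p)/F$ of degree at most $N$.

\begin{thm}\label{thm:vanishing}
Given $q,N,s$ and an odd integer $D\geq 1$, there is $N'\ge N$ with the following property. Let $F$ be any field over $\Lambda$. Let $E_i$, $i\in I$, be finitely many subextensions of $F_\sep/F$ of degree at most $N$, and put $E_J=\bigotimes_{i\in J}E_i$. Then the natural map
\[
\pi_D\Big(\colim_{J\subseteq I,\ |J|\le s}K^+(E_J)/q\Big)\longrightarrow K_D(F^{\le N'};\Z/q)
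\]
is zero. If all $E_i$ lie in $F(p)$, the same holds with $F_p^{\le N'}$ in place of $F^{\le N'}$.
\end{thm}

We first treat $F^{\le N'}$. The changes needed for $F_p^{\le N'}$ are given at the end of the section.

Let $\sP$ be the category of pairs $(R,S)$, where $R$ is an absolutely flat $\Lambda$-algebra and $S$ is an absolutely flat $R$-algebra whose residue fields are separably closed. We allow the zero ring. We bound the cardinalities of all rings by a fixed infinite cardinal. This does no harm, since a sequence of counterexamples to the theorem, one for each $N'$, would satisfy such a bound.

For $(R,S)\in\sP$ and $n\ge1$, let $S_n\subseteq S$ be the $R$-subalgebra generated by the images of all homomorphisms of $R$-algebras $A\to eS$. Here $e\in S$ is any idempotent, and $A$ is finite \'etale over $R$ of rank at most $n$. This construction is functorial, and for fixed $R$ it commutes with finite products in $S$. For the pair $(F,F_\sep)$ it gives $F^{\le n}$. We define functors from $\sP$ to spectra by
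\[
M(R,S)=K(S)/q,\qquad M_n(R,S)=K(S_n)/q,\qquad\Psi_n=\operatorname{cofib}(\tau_{\le D}M_n\to\tau_{\le D}M).
\]
The functors $\Psi_n$ are $(D+1)$-truncated and commute with finite products in $S$.

\begin{defn}
A functor $\Phi$ from $\sP$ to spectra is \emph{small} if $\colim_n\map(\Phi,\Psi_n)=0$, where $\map$ denotes the spectrum of natural transformations.
\end{defn}

\begin{lem}\label{lem:closure}
\begin{enumerate}
\item[(a)] Shifts and finite colimits of small functors are small.
\item[(b)] Suppose that for every $k$ there are a small functor $\Phi'$ and a map $\Phi'\to\Phi$ or $\Phi\to\Phi'$ with $k$-connective cofibre. Then $\Phi$ is small.
\item[(c)] The realization of a simplicial diagram of connective small functors is small.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is clear. If $\Theta$ is $k$-connective, then $\map(\Theta,\Psi_n)$ is $(D+1-k)$-truncated for all $n$. This gives (b). For (c), apply (a) and (b) to the skeleta of the semi-simplicial realization.
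\end{proof}

Let $\Lambda_0$ be a finitely generated $\Lambda$-algebra, and let $\Lambda_1$ be a finite \'etale $\Lambda_0$-algebra. Let $h(R,S)$ be the set of compatible pairs of $\Lambda$-algebra maps $\Lambda_0\to R$, $\Lambda_1\to S$. We call such a functor $h$ a \emph{family}. Finite products of families are families.

\begin{lem}\label{lem:family}
For every family $h$, the functor $\Sigma^\infty_+h$ is small.
\end{lem}
\begin{proof}
Let $\sP_h$ be the category of triples $(R,S,y)$ with $y\in h(R,S)$. Then $\map(\Sigma^\infty_+h,\Psi_n)$ is the limit of $\Psi_n$ over $\sP_h$.

Let $R_0$ be the universal absolutely flat $\Lambda_0$-algebra, and let $B_0=\Lambda_1\otimes_{\Lambda_0}R_0$. A countable ring has only countably many finite \'etale algebras. So there is a tower $B_0\to B_1\to\cdots$ of faithfully flat finite \'etale maps such that every faithfully flat finite \'etale algebra over $B=\colim B_j$ has a section. The residue fields of $B$ are separably closed. Indeed, a finite separable extension of one of them spreads out to an open and closed subset of $\Spec B$, and we can extend it by the trivial cover on the complement.

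Let $B^{(a)}$ be the $(a+1)$-fold tensor power of $B$ over $B_0$. It is a filtered colimit of finite \'etale $B$-algebras. Hence $[a]\mapsto(R_0,B^{(a)})$ is a cosimplicial object of $\sP_h$.

Let $(R,S,y)\in\sP_h$. Every faithfully flat finite \'etale $S$-algebra has a section, because it has one at each point of the profinite space $\Spec S$. So the set $\Omega$ of $B_0$-algebra maps $B\to S$ is non-empty. The maps from our cosimplicial object to $(R,S,y)$ form the simplicial set $[a]\mapsto\Omega^{a+1}$, which is contractible. By the cofinality theorem (Quillen's Theorem A),
\[
\map(\Sigma^\infty_+h,\Psi_n)\simeq\operatorname{Tot}\Psi_n(R_0,B^{(\bullet)}).
\]
Totalization commutes with filtered colimits of uniformly truncated cosimplicial spectra. Finally, $B^{(a)}$ is a filtered colimit of finite \'etale $R_0$-algebras, so it is the union of its subalgebras $(B^{(a)})_n$. Therefore $\colim_n\Psi_n(R_0,B^{(a)})=0$ for each $a$.
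\end{proof}

\begin{lem}\label{lem:Ksmall}
Let $h$ be the family defined by $\Lambda_0\to\Lambda_1$, and let $A$ be a commutative $\Lambda_0$-algebra which is free of finite rank as a module. For $y\in h(R,S)$ put $A_y=A\otimes_{\Lambda_0}R$. Then the functor
\[
(R,S)\mapsto\bigoplus_{y\in h(R,S)}K^+(A_y)
\]
is small.
\end{lem}
\begin{proof}
Call a functor $\Theta$ from rings to spectra \emph{good} if $(R,S)\mapsto\bigoplus_y\Theta(A_y)$ is small. The Weil restriction of $\GL_r^j$ from $A$ to $\Lambda_0$ is affine of finite type. So $\coprod_y\GL_r(A_y)^j$ is a family, and $\Sigma^\infty_+\GL_r^j$ is good by Lemma~\ref{lem:family}.

By Lemma~\ref{lem:closure}(c), $\Sigma^\infty_+(B\!\GL_r)^j$ is good for all $r$ and $j$. The rings $A_y$ are zero-dimensional, and in our application they are finite \'etale over $R$, hence absolutely flat. (Theorem~\ref{thm:stability} holds in either case, since these rings have stable rank one.) By that theorem and Lemma~\ref{lem:closure}(b), the functors
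\[
\Sigma^\infty_+(B\!\GL)^j\simeq\Sigma^\infty_+(\Omega^\infty K^+)^j
\]
are good.

Put $Y_k=\Omega^\infty\Sigma^kK^+$. The space $Y_{k+1}$ is the bar construction of $Y_k$, whose terms are powers of $Y_k$. By induction on $k$, all $\Sigma^\infty_+Y_k^j$ are good. Hence $\Sigma^{-k}\Sigma^\infty Y_k$ is good. By the Freudenthal suspension theorem, the map $\Sigma^{-k}\Sigma^\infty Y_k\to K^+$ has $k$-connective cofibre. So $K^+$ is good by Lemma~\ref{lem:closure}(b).
\end{proof}

\begin{lem}\label{lem:Msmall}
The functor $M$ is small.
\end{lem}
\begin{proof}
The constant functor $\Sph$ is small, by Lemma~\ref{lem:family} with $\Lambda_0=\Lambda_1=\Lambda$. The Eilenberg--MacLane spectrum $H(\Z/q)$ has finitely many cells in each dimension, so it is small too.

The group $K_j(S;\Z/q)$ is the group of global sections of a sheaf on the profinite space $\Spec S$, whose stalks are the corresponding groups of the residue fields. By Theorem~\ref{thm:even}, $\pi_jM=0$ for odd $j$, and $\beta^j$ identifies $\pi_{2j}M(R,S)$ with the group of locally constant functions $\Spec S\to\Z/q$.

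Give $\sP^{\rm op}$ the topology whose coverings come from finite product decompositions of $S$. Then $\Psi_n$ is a sheaf, and $\pi_{2j}M$ is the sheafification of the constant presheaf $\Z/q$. Hence $\map(H\pi_{2j}M,\Psi_n)\simeq\map(H(\Z/q),\Psi_n)$. So all Postnikov truncations of $M$ are small, and Lemma~\ref{lem:closure}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
A \emph{label} $y$ for $(R,S)$ is an \'etale $R$-algebra structure $A_y$ on one of the modules $R^b$, $1\le b\le N$, together with an $R$-algebra map $A_y\to S$. For fixed $b$ the labels form a family. Here $\Spec\Lambda_0$ is the scheme of structure constants with invertible discriminant, and $\Lambda_1$ is the universal algebra.

Consider the category whose objects are the tuples $(y_1,\dots,y_a)$ of labels with $0\le a\le s$, and whose morphisms are the injections of index sets which preserve labels. Let $\Phi(R,S)$ be the colimit of $K^+(A_{y_1}\otimes_R\dots\otimes_RA_{y_a})/q$ over this category. There is a natural map $\Phi\to M_N$.

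The functor $\Phi$ is small. To see this, write it as the realization of the simplicial replacement of the diagram. A $k$-simplex of the nerve consists of a chain of $k$ injections between sets $\{1,\dots,a\}$ with $a\le s$, together with a labelling of the last set. There are finitely many such chains. So each term of the simplicial replacement is a finite sum of functors as in Lemma~\ref{lem:Ksmall}, reduced modulo $q$, and Lemma~\ref{lem:closure} applies.

For any small $\Theta$ we have, by definition,
\[
\colim_n\map(\Theta,\tau_{\le D}M_n)\simeq\map(\Theta,\tau_{\le D}M).
\]
Taking $\Theta=M$, we obtain for some $n\geq N$ a map $r\colon M\to\tau_{\le D}M_n$ which lifts the canonical map $M\to\tau_{\le D}M$. The two maps
\[
\Phi\to M_N\to\tau_{\le D}M_n\qquad\text{and}\qquad\Phi\to M\xrightarrow{\ r\ }\tau_{\le D}M_n
\]
become homotopic in $\tau_{\le D}M$. Taking $\Theta=\Phi$, we see that they become homotopic in $\tau_{\le D}M_{N'}$ for some $N'\ge n$. Since $D$ is odd, $\pi_DM=0$. Therefore $\pi_D\Phi\to\pi_DM_{N'}$ is zero on all of $\sP$.

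Now evaluate at $(F,F_\sep)$. A choice of bases makes the $E_i$ into labels. After ordering $I$, we see that the map in the theorem factors through $\pi_D\Phi(F,F_\sep)$. This proves the first statement.

For the second statement we use \emph{Kummer towers}, that is, algebras obtained by finitely many extensions $B\to B[T]/(T^p-u)$ with $u\in B^\times$. In the definition of $\sP$ we now ask only that every element of every residue field of $S$ be a $p$-th power. Equivalently, every unit of $S$ is a $p$-th power. In the definitions of $S_n$, families and labels we replace finite \'etale algebras by Kummer towers. The towers of a given length are parametrized by an affine scheme of finite type, so labels of a given rank again form a family.

In Lemma~\ref{lem:family} we take for $B_0\to B_1\to\cdots$ a Kummer tower in which every unit eventually becomes a $p$-th power. Then $\Omega$ is again non-empty. Each $B^{(a)}$ is a colimit of Kummer towers over $R_0$, and its residue fields are residue fields of $B$. In Lemma~\ref{lem:Msmall} we use the second case of Theorem~\ref{thm:even}. The rest of the argument is unchanged. We evaluate at $(F,F(p))$, noting that every finite subextension of $F(p)/F$ is a Kummer tower.
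\end{proof}

\section{Composita of bounded degree over fields of finite dimension}\label{sec:main}

\begin{prop}\label{prop:central}
Given $p,d,N$, there is $N'$ with the following property. Let $F$ be a field of dimension at most $d$. Let $L_0\subseteq L$ be finite Galois extensions of $F$ such that $\Gal(L/L_0)$ is a central subgroup of $\Gal(L/F)$ of exponent dividing $p$.
\begin{enumerate}
\item[(a)] If $L_0\subseteq F^{\le N}$, then $L\subseteq F^{\le N'}$.
\item[(b)] If $F$ contains a primitive $p$-th root of unity and $L_0\subseteq F_p^{\le N}$, then $L\subseteq F_p^{\le N'}$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with some choices which depend only on $p$ and $d$. Let $T=\Sigma^\infty B(\Z/p)$ and $T'=\tau_{\le d+2}T$. The homotopy groups of $T$ are finite $p$-groups. So we can fix $q=p^k$, $k\ge4$, such that multiplication by $q$ is null on $T'$. Put $Y=T'/q$. The boundary map $Y\to\Sigma T'$ has a section, and we let
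\[
u\colon\Sigma T\to\Sigma T'\to Y
\]
be the resulting map.

If ${\rm char}(F)\ne p$, we replace $F,L_0,L$ by their composita with $F(\zeta_q)$. This multiplies the final bound by at most $q$, and in case (b) we have $F(\zeta_q)\subseteq F(p)$. Then $F$ is a field over $\Lambda$ and $\cd_pF\le d$.

Next we replace $N$ by $N!$ and enlarge $L_0$, and with it $L$. So we may assume that $L_0$ is the compositum of finitely many Galois extensions $E_i/F$, $i\in I$, of degree at most $N$. In case (b) they lie in $F(p)$. Since $\Gal(L/L_0)$ is central and elementary abelian, it suffices to treat the case where it has order $p$.

We put
\[
H_i=\Gal(E_i/F),\qquad\Gamma=\Gal(L_0/F)\subseteq X=\prod_iH_i,\qquad\tilde\Gamma=\Gal(L/F),
\]
and we identify $Z=\Gal(L/L_0)$ with $\Z/p$. Let $x\in H^1(L_0,\Z/p)$ be the character $G_{L_0}\to Z$. We have to show that $x$ vanishes over $F^{\le N'}$, respectively over $F_p^{\le N'}$.

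\medskip
\noindent{\bf Case 1:} ${\rm char}(F)=p$. Apply Proposition~\ref{prop:lift} to the spectrum $\Sigma^2H\F_p$, and inflate. For some $s=s(p,N)$ we obtain a class in $H^1(F,P_s(X))$ which gives $x$ upon restriction to $L_0$ and evaluation at $1$. Since $\cd_pF\le1$, this class lifts along the surjection $\bigoplus_{|J|\le s}C(X_J)\to P_s(X)$. So $x$ is a sum of restrictions of characters of the stabilizers of the points $1\in X_J$. These stabilizers have index at most $N^s$ in $G_F$. Hence we can take $N'=pN^{s+1}$.

\medskip
\noindent{\bf Case 2:} ${\rm char}(F)\ne p$. We view $u$ as an element of $\pi_1Y^{hZ}$ which is trivial at the base point of $BZ$. Let $s$ be given by Proposition~\ref{prop:lift} for $N$ and $Y$. For an \'etale sheaf of spectra $\sF$ on $F$, restriction to $L_0$ followed by $\mathrm{ev}$ gives a natural map
\[
\epsilon\colon\RG(F,\sS_s\otimes\sF)\to\RG(L_0,\sF).
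\]
By Proposition~\ref{prop:lift} and inflation, there is $\eta\in\pi_1\RG(F,\sS_s\otimes Y)$ such that $\epsilon(\eta)$ is the inflation of $u$ along $x$. The leading term of $\epsilon(\eta)$ is the homomorphism
\[
G_{L_0}\xrightarrow{\ x\ }\Z/p=\pi_2(\Sigma T)\xrightarrow{\ u_*\ }\pi_2Y.
\]
The fibre of $T/q\to Y$ is $(d+3)$-connective, and $\cd_pF\le d$. So $\pi_2(T/q)=\pi_2Y$, and $\eta$ lifts to a class $\eta'\in\pi_1\RG(F,\sS_s\otimes T/q)$.

The inclusion $\Z/p\simeq\mu_p\subseteq\GL_1(F)$ gives a map $T\to K(F)$, and hence a map of sheaves $T/q\to\sK$. The composite
\[
\Z/p\xrightarrow{\ u_*\ }\pi_2(T/q)\to K_2(F_\sep;\Z/q)\xrightarrow{\ \partial\ }K_1(F_\sep)
\]
is the inclusion of $\mu_p$, because $u$ comes from a section of the boundary map. In particular $\Z/p\to\pi_2\sK$ is injective.

Choose $t$ such that $D=2t+1\ge d+s+2$. Map $\eta'$ to $\sK$ and multiply it by $\beta^t$. We obtain a class
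\[
\xi\in\pi_D\RG(F,\sS_s\otimes\sK).
\]
By Theorem~\ref{thm:even}, multiplication by $\beta^t$ is injective on $\pi_2\sK$. So $\epsilon(\xi)$ has leading term $\iota\circ x$, where $\iota\colon\Z/p\to\pi_{D+1}\sK\simeq\Z/q$ is injective.

We now return from \'etale $K$-theory to $K$-theory. Put $E_J=\bigotimes_{i\in J}E_i$. Then $X_J=\Hom_F(E_J,F_\sep)$ as $G_F$-sets, and the point $1$ corresponds to the product map $E_J\to L_0$. Hence
\[
\RG(F,\sS_s\otimes\sK)\simeq\colim_{|J|\le s}\RG(E_J,\sK),
\]
and $\epsilon$ is induced by the product maps. So we have a commutative square
\[
\begin{array}{ccc}
\displaystyle\colim_{|J|\le s}K^+(E_J)/q&\longrightarrow&K(L_0)/q\\[2mm]
\big\downarrow&&\big\downarrow\\[2mm]
\RG(F,\sS_s\otimes\sK)&\overset{\epsilon}{\longrightarrow}&\RG(L_0,\sK).
\end{array}
\]
By Theorem~\ref{thm:QL}, each map $K^+(E_J)/q\to\RG(E_J,\sK)$ has $d$-truncated fibre. The nerve of the indexing poset has dimension at most $s$. So the left vertical map has $(d+s)$-truncated fibre, and it is surjective on $\pi_D$. Thus $\xi$ lifts to the upper left corner.

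The numbers $q,s,D$ depend only on $p,d,N$. Let $N'$ be given by Theorem~\ref{thm:vanishing}. Then $\epsilon(\xi)$ vanishes over $F^{\le N'}$, and in case (b) over $F_p^{\le N'}$. So does its leading term $\iota\circ x$, and therefore so does $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to consider finite extensions $L/F$. We use induction on $\ell$, the case $\ell=0$ being trivial. Let $\Gamma=\Gal(L/F)$, and let $\Gamma_1$ be the first term of a series of type $(\ell,c)$. By induction, its fixed field $L_0$ lies in $F^{\le N}$ for some $N=N(d,\ell-1,c)$.

The group $\Gamma_1$ is a direct product of minimal normal subgroups of $\Gamma$ of order at most $c$. So $L$ is a compositum of Galois extensions of $F$ whose groups over $L_0$ are the single factors. We may therefore assume that $\Gamma_1$ is itself minimal normal, of order at most $c$. Let $F_1$ be the fixed field of the centralizer of $\Gamma_1$ in $\Gamma$. Then $[F_1:F]\le c!$.

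If $\Gamma_1$ is non-abelian, it has trivial centre. Hence $L=L_0F_1$, and we are done.

Otherwise $\Gamma_1$ is an elementary abelian $p$-group for some $p\le c$. Then $F_1\subseteq L_0$, and $\Gamma_1$ is central in $\Gal(L/F_1)$. The field $F_1$ has dimension at most $d$, and $L_0\subseteq F_1^{\le N}$. By Proposition~\ref{prop:central}(a),
\[
L\subseteq F_1^{\le N'}\subseteq F^{\le c!N'},
\]
where $N'$ depends only on $p,d,N$. We take the maximum of these bounds over the primes $p\le c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The group $\Gal(F^{\le N}/F)$ embeds in a power of the symmetric group on $N$ letters, so (a) implies (b). By Birkhoff's theorem \cite[Chapter 1]{Ne}, a finite group which satisfies the laws of a finite group $H$ is a quotient of a subgroup of a finite power of $H$. So (b) implies (c) by Corollary~\ref{cor:type}. Finally (c) implies (a) by Theorem~\ref{thm:main}.
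\end{proof}

\begin{rmk}
The dimension was used only in Case 2 of Proposition~\ref{prop:central}, to lift $\eta$ from $Y$ to $T/q$ and to apply Theorem~\ref{thm:QL}. It enters the bounds through $q$, $s$ and $D$.
\end{rmk}

\section{Comparison between filtrations}\label{sec:filtrations}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
The second and third inclusions hold in every pro-$p$-group \cite[Section 6]{MT2}. For the first, we claim that there is $N_n$, depending only on $p,d,n$, such that the fixed field of $G^{(n)}$ lies in $F_p^{\le N_n}$.

We take $N_1=1$. Let $L/F$ be a finite Galois $p$-extension whose group $\Gamma$ satisfies $\Gamma^{(n+1)}=1$. Then $\Gamma^{(n)}$ is central of exponent dividing $p$, and by induction its fixed field lies in $F_p^{\le N_n}$. Proposition~\ref{prop:central}(b) now provides $N_{n+1}$. This proves the claim.

Put $m=N_n$, and let $U$ be an open subgroup of $G$ of index at most $m$. Since $G$ is a pro-$p$-group, its permutation representation on $\F_p[G/U]$ is unipotent. So $G_{\langle m\rangle}$ acts trivially on it, that is, $G_{\langle m\rangle}\subseteq U$. Hence $G_{\langle m\rangle}$ fixes $F_p^{\le m}$, and the claim gives $G_{\langle m\rangle}\subseteq G^{(n)}$.
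\end{proof}

\begin{rmk}
Thus a single finite group suffices at each level. Over the fields of Theorem~\ref{thm:kernel}, every Galois $p$-extension whose group $\Gamma$ satisfies $\Gamma^{(n)}=1$ lies in a compositum of Galois extensions whose groups embed in $\U_m(\F_p)$. Such a group $\Gamma$ has type $(n-1,p)$. So without roots of unity, Theorem~\ref{thm:main} still places the extension in a compositum of bounded degree.
\end{rmk}

\section*{Appendix}
\setcounter{thm}{0}
\renewcommand{\thethm}{A.\arabic{thm}}

The first example shows that in Theorem~\ref{thm:main} the small extensions must in general be sought outside the given one, also for perfect groups.

\begin{ex}
Let $\Gamma_r$ be the central product of $r$ copies of ${\rm SL}_2(\F_5)$. It has type $(2,60)$, and its centre has order $2$. An irreducible complex representation which is non-trivial on the centre is a tensor product of $r$ faithful representations of ${\rm SL}_2(\F_5)$. So it has dimension at least $2^r$. Hence every subgroup of index less than $2^r$ contains the centre, and a $\Gamma_r$-extension is not generated by its subextensions of degree less than $2^r$. Nevertheless, over a field $F$ of dimension at most $d$, all $\Gamma_r$-extensions lie in $F^{\le N}$, with $N$ depending only on $d$.
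\end{ex}

The second example shows that our theorems do not follow from finite dimension together with quadraticity of the cohomology ring. It refines the construction of Efrat, Min\'a\v{c} and T\^an in \cite[Appendix]{MT2}.

\begin{ex}
Given $N$, choose a finite triangle-free graph, with ordered vertices, whose chromatic number exceeds $N$. Let $G$ be the pro-$p$-group with generators $a$, $b$ and $x_v$, one for each vertex $v$, and with relations
\[
[x_v,x_w]=z\quad\text{for each edge }v<w,\qquad\text{where }z=[[a,b],b].
\]
A homomorphism from $G$ to a group of order at most $N$ takes the same value on two adjacent generators. So it kills $z$.

On the other hand $z\notin G_{(4)}$. To see this, use the Magnus expansion $a\mapsto1+A$, $b\mapsto1+B$, $x_v\mapsto1+X_v$ over $\F_p$. The relations have the linearly independent quadratic initial forms $[X_v,X_w]$. If an element of the ideal of relations has no quadratic part, then its cubic part therefore lies in the ideal generated by the $X_v$. But the initial form of $z-1$ is $[[A,B],B]\ne0$. So $z-1$ does not lie in the fourth power of the augmentation ideal of $\F_p[[G]]$.

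Let $g$ be the number of generators and $e$ the number of edges. Since the graph has no triangles, the algebra defined by the initial forms has Hilbert series $(1-gt+et^2)^{-1}$ \cite{CF}. So these forms are strongly free, and $\cd G=2$ by \cite{Fo}. The ring $H^*(G,\F_p)$ is the exterior algebra on the dual generators modulo the products of non-adjacent pairs, which is quadratic. Taking $N=|\U_m(\F_p)|$, we obtain for every $m$ a pro-$p$-group of cohomological dimension $2$, with quadratic cohomology, such that $G_{\langle m\rangle}\not\subseteq G_{(4)}$.
\end{ex}

\end{document}
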